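\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\fc}{\mathfrak c}
\newcommand{\nr}{\mathrm{near}}
\newcommand{\fr}{\mathrm{far}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{lemma}[thm]{Lemma}
\newenvironment{proof}{\begin{trivlist}\item[]{\em Proof:}}{\hfill$\Box$\end{trivlist}}
\newenvironment{proofthm}{\begin{trivlist}\item[]{\em Proof of the Theorem:}}{\hfill$\Box$\end{trivlist}}
\allowdisplaybreaks[2]

\begin{document}

\title{Finite time pinch-off of a smooth $\alpha$-patch}
\author{Claude}
\date{Autonomous unpublished manuscript}
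\maketitle

\begin{abstract}
For every $1<\al<2$ we construct a bounded, simply connected $\al$-patch with $C^\infty$ boundary that becomes singular in finite time, in the whole plane and without forcing. A neck of the patch closes at one point, the curvature blows up, and the patch winds into a logarithmic spiral.
\end{abstract}

\section{Introduction}

This paper shows that a single smooth patch can break in finite time under the generalized surface quasi-geostrophic equation
\[
\p_t\theta+u\cdot\nabla\theta=0,\qquad u=\nabla^\perp(-\Delta)^{-1+\frac\al2}\theta\qquad\text{in }\mathbb R^2 .
\]
The case $\al=0$ is the Euler equation, and $\al=1$ is the SQG equation of Constantin, Majda and Tabak \cite{CMT}. An \emph{$\al$-patch} \cite{CFMR} is a solution which is the characteristic function of a moving domain $\Omega(t)$. We identify $\mathbb R^2$ with $\mathbb C$ and write $X\wedge Y=\mathrm{Im}(\bar XY)$. If $X(\sigma,t)$ parametrizes $\p\Omega(t)$ counterclockwise, the patch equation is
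\begin{equation}\label{patch}
X_\sigma\wedge X_t=\p_\sigma\big[\psi(X)\big],\qquad \psi(X)=\int_{\Omega(t)}G(X-X')\,dX',\qquad G(X)=\frac{\text{const}}{|X|^{\al}} .
\end{equation}
Only the normal velocity is prescribed. The constant can be changed by rescaling time, and its sign by a reflection.

Smooth patches exist for a short time. This is due to Rodrigo \cite{Rodrigo} and Gancedo \cite{Gancedo} for $\al\le1$ (see \cite{ChenSun} for a recent account), and to Chae, Constantin, C\'ordoba, Gancedo and Wu \cite{CCCGW} for $1<\al<2$. In the latter range Gancedo and Patel \cite{GP} proved existence and uniqueness in $H^3$. Vortex patches stay smooth forever \cite{Chemin,BC}, and the basic question is whether this can fail for $\al>0$.

Simulations indicate that it can. Two patches collide in \cite{CFMR}. One elongated patch develops a closing neck in the computations of Scott and Dritschel \cite{SD} and of Castro, C\'ordoba, G\'omez-Serrano and Mart\'in Zamora \cite{CCGM}. The latter authors proved that ellipses do not rotate and that convexity can be lost, for all $0<\al<2$, and left the collapse of the arc-chord condition as a numerical observation. It is known that two arcs cannot meet while the boundary stays sufficiently regular \cite{GS,KL,JZ1}.

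In the rigorous examples that we know of, the initial patch is unbounded or is already in contact with a wall or with another patch. Kiselev, Ryzhik, Yao and Zlato\v s \cite{KRYZ} obtained singularities, for small $\al$, for patches attached to the boundary of a half-plane, and \cite{GP} reached $\al<1/3$. Jeon and Zlato\v s \cite{JZ2} transferred this to touching patches in the plane for $\al\le1/3$. Closest to our work, G\'omez-Serrano and Pasquariello \cite{GSP} recently found unbounded self-similar fronts that form a corner, for $7/4<\al<2$.

We prove the following for every $1<\al<2$.
\begin{itemize}
\item The limit equation for a thin filament has self-similar solutions whose thickness vanishes at one point (Theorem \ref{profile}).
\item There is a bounded, simply connected $\al$-patch with $C^\infty$ boundary which follows such a solution. Its curvature and its arc-chord constant blow up in finite time (Theorem \ref{main}).
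\end{itemize}
The SQG case $\al=1$ is not covered; see Remark \ref{limits}.

The difficulty is that a thin filament is unstable on a time scale much shorter than that of the collapse. The error of the approximation therefore cannot be removed by a Cauchy problem, forward or backward. We remove it by a fixed point in space-time, of which the initial patch is an output. Long waves satisfy an elliptic equation in space-time, as in the singular vortex sheets of Duchon and Robert \cite{DR} and Caflisch and Orellana \cite{CO}. The marginal and the stable waves leave the neck quickly, and we control them with a multiplier of the kind introduced by Kato \cite{Kato}. We also use Kondrat'ev's Mellin transform method \cite{Kon} and Meyer's telescoping of a nonlinearity \cite{Meyer}.

Section 2 derives the limit equation. Section 3 constructs its spiralling solutions and their perturbations. Section 4 turns them into exact patches.

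\section{Thin filaments}

From now on $1<\al<2$, and $G$ is normalized by $\int_{\mathbb R}G(u+i)\,du=g_0:=(3-\al)2^{\al-2}$. We fix an even cutoff $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$.

Given a curve $z(\mu,t)$ with curvature $\kappa$, put
\[
w=z_\mu,\qquad h=1/|w|,\qquad n=i/\bar w .
\]
The \emph{filament} $\{z+\nu n:|\nu|\le1\}$ has half-thickness $h$ and edges $z\pm n$. Write $\psi(z\pm n)=\psi_e\pm\psi_o$. Since $w\wedge n=1$, the defect in \eqref{patch} on the two edges is
\begin{equation}\label{defect}
(z\pm n)_\mu\wedge(z\pm n)_t-\p_\mu(\psi_e\pm\psi_o)=\big(w\wedge z_t+n_\mu\wedge n_t-\p_\mu\psi_e\big)\pm\p_\mu\big(n\wedge z_t-\psi_o\big).
\end{equation}
For $F=|w|^{\al-4}w$ one has
\begin{equation}\label{Fid}
w\wedge iF_\mu=\tfrac{3-\al}{2-\al}\,\p_\mu h^{2-\al},\qquad n\wedge iF_\mu=\kappa h^{3-\al}.
\end{equation}
The next lemma therefore identifies the limit equation of a thin filament as
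\begin{equation}\label{model}
z_t=i\,\p_\mu\big(|z_\mu|^{\al-4}z_\mu\big).
\end{equation}

Given a length $\rho$ and a small constant $c_0$, let $G^\nr(X)=G(X)\chi(|X|/c_0\rho)$ and $G^\fr=G-G^\nr$, and split $\psi=\psi^\nr+\psi^\fr$ accordingly. The length may depend on the parameter $x$ of the point of evaluation, provided $|\p_x^l\rho|\lesssim\rho^{1-l}$.

\begin{lemma}\label{long}
Let $x$ be a parameter with $|z_x|\asymp1$. Suppose that, within distance $\rho$ of the point considered, $h\asymp\ep\rho$ with $\ep$ small and $|\p_x^lz_x|+h^{-1}|\p_x^ln|\lesssim\rho^{-l}$.

(i) We have
\[
\psi_e^\nr=\tfrac{3-\al}{2-\al}h^{2-\al}+O(h\rho^{1-\al}),\qquad\psi_o^\nr=\kappa h^{3-\al}+O(h^2\rho^{-\al}).
\]
The errors keep their size under $(\rho\p_x)^l$, and this uses the hypothesis up to order $l+2$.

(ii) Let $(\dot z,\dot n)$ be an arbitrary variation of $(z,n)$, let $1/\rho\le\la\lesssim1/h$, and put $U=(\dot z_x,\dot n/h,\dot n_x/\la h)$. Compare the variations of $\psi_e^\nr$ and $\psi^\nr_o$ at $x$ with those of the straight strip obtained by freezing $z_x$ and $n$ at $x$. The differences are superpositions of translates $U(x-u)$, $|u|\le\rho/4$, of total mass respectively
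\[
O\big(h^{2-\al}\ep^{\al-1}\big)\qquad\text{and}\qquad O\big(\la h^{3-\al}(\ep^{\al-1}+(\la\rho)^{-1})\big).
\]
The majorants are uniform on intervals of length $\rho$, and persist when $\rho\p_x$ is applied to the coefficients.
\end{lemma}

\begin{proof}
Let $P=z(x)-z(x-u)$ and $Q=n(x)-\nu n(x-u)$. Then
\[
\psi^\nr(z\pm n)=\int\!\!\int_{-1}^1G^\nr(P\pm Q)\,\big[(z_x\pm\nu n_x)\wedge n\big](x-u)\,d\nu\,du .
\]
Put $R=|u|+h$ and $D=|u|+(1-\nu)h$. The integrand is a function of the data
\[
\mathbf d=\Big(\frac Pu,\ z_x(x-u),\ \frac{n(x)}h,\ \frac{n(x-u)}h,\ \frac Rh\,\frac{n(x)-n(x-u)}u,\ \frac Rh\,n_x(x-u)\Big),
\]
which differ from the data $\mathbf d_0$ of the frozen strip by $O(R/\rho)$. Near $\mathbf d_0$ we have $|P\pm Q|\asymp D$ and $|Q|\lesssim hD/R$. So the integrand of $\psi_e^\nr$ is $O(hD^{-\al})$. By the mean value theorem for $|u|\gg h$, that of $\psi_o^\nr$ is $O(h^2D^{-\al}/R)$. The same bounds hold for all derivatives in $\mathbf d$. In $\psi_e^\nr$ the derivative in the last component carries a further factor $h^2/R^2$. Moreover
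\[
\iint D^{-\al}\,d\nu\,du\lesssim h^{1-\al},\qquad\iint_{|u|\le\rho}RD^{-\al}\,d\nu\,du\lesssim\rho^{2-\al}.
\]

For (i), expand in powers of $R/\rho$, to order zero for $\psi_e^\nr$ and to order one for $\psi_o^\nr$. The remainders have the stated sizes, and so has the effect of removing the cutoff from the explicit terms. Differentiation in $x$ at fixed $u$ preserves these bounds. Order zero gives $g_0(2h)^{2-\al}/(2-\al)$ for $\psi_e$ and $0$ for $\psi_o$.

The first order term of $\psi_o$ is linear in $\kappa$, $h_x$ and $|z_x|_x$. Reflection in the normal line shows that only $\kappa$ occurs. To find its coefficient take a circular arc with $h$ constant, and normal coordinates $y=\pm h$, $y'\in[-h,h]$. To first order $|X-X'|^2=(y-y')^2+u^2(1-\kappa(y+y'))$, and the area element is $(1-\kappa y')\,dy'du$. After an integration by parts in $u$ the first order term is
\[
\kappa g_0\int_{-h}^h|y-y'|^{1-\al}\,\frac{y-y'}2\,dy'=\pm\kappa h^{3-\al}.
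\]

For (ii), the variation of $\mathbf d$ is a superposition of translates of $U$. Its mass is $O(1)$ in the first five components and $O(\la R)$ in the last. Evaluating the differential of the integrand at $\mathbf d_0$ instead of $\mathbf d$ makes an error smaller by the factor $R/\rho$. The resulting masses are $O(h\rho^{1-\al})$ and $O(h^{3-\al}/\rho+\la h^2\rho^{1-\al})$.
\end{proof}

For shorter waves we need the exact linearization. Moving the point of evaluation is the same as translating the patch the other way. Hence a variation $\dot X$ of the boundary changes $\psi(X(\sigma))$ by
\begin{equation}\label{var}
\oint G\big(X(\sigma)-X(\sigma')\big)\;X_\sigma(\sigma')\wedge\big(\dot X(\sigma)-\dot X(\sigma')\big)\,d\sigma' ,
\end{equation}
and likewise with $G^\nr$. Take a straight strip of half-thickness $h$, with inward displacements $v_1,v_2$ of its edges. Then \eqref{var} is the Fourier multiplier
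\[
\begin{pmatrix}c_\al|k|^{\al-1}-B(0)&-B(k)\\-B(k)&c_\al|k|^{\al-1}-B(0)\end{pmatrix},\qquad B(k)=\int G(u+2ih)\cos(ku)\,du ,
\]
where $c_\al|k|^{\al-1}=\int G(u)(1-\cos ku)\,du$; compare \cite{HSZ}. It acts as a scalar $A_s$ on the sinuous part $v^s=(v_1-v_2)/2$, and as $A_v=A_s-2B$ on the varicose part $v^v=(v_1+v_2)/2$. Each of $A_s,A_v,B$ is $h^{1-\al}$ times a function of $\xi=|k|h$, and $B$ decays exponentially in $\xi$.

\begin{lemma}\label{flat}
There are $0<\xi_0<\xi_1<\xi_2$ such that
\begin{align*}
A_s\asymp h^{1-\al}\xi^2,\quad-A_v\asymp h^{1-\al}&\qquad\text{for }\xi\le\xi_2,\\
\p_k(kA_s)\gtrsim|k|^{\al-1},\quad\p_k(kA_v)\gtrsim|k|^{\al-1}&\qquad\text{for }\xi\ge\xi_0 .
\end{align*}
\end{lemma}

\begin{proof}
Writing $|X|^{-\al}$ as a superposition of Gaussians gives
\[
B=c\int_0^\infty s^{\frac{\al-3}2}e^{-4h^2s}e^{-k^2/4s}ds,\qquad A_s=c\int_0^\infty s^{\frac{\al-3}2}(1-e^{-4h^2s})(1-e^{-k^2/4s})\,ds .
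\]
So $A_s>0$, and $A_s\asymp h^{1-\al}\xi^2$ for bounded $\xi$ because $\al>1$. Both $A_s$ and $A_v$ have positive derivative in $|k|$ and behave like $c_\al|k|^{\al-1}$ at infinity. Since $A_v(0)<0$, the function $A_v$ has one zero $\xi_c>0$, which is simple. Take $\xi_0<\xi_1<\xi_2$ slightly below $\xi_c$.
\end{proof}

\section{Spiralling solutions}

We fix exponents
\begin{equation}\label{exps}
1<a<\frac4{5-\al},\qquad b=2-(2-\al)a,\qquad\text{so that}\quad1<a<3a-2<b<\al .
\end{equation}
The singular time will be $t=0$, and $\tau=-t$.

\begin{thm}\label{profile}
Equation \eqref{model} has a solution $z_0$ for $t<0$, odd in $\mu$, which extends smoothly and with $0<h_0<\infty$ to $t=0$, $\mu\neq0$. In terms of its arclength $x$, measured from $\mu=0$, there is $\gamma_0\ne0$ such that
\[
z_0(\Lambda x,\Lambda^bt)=\Lambda^{1+i\gamma_0}z_0(x,t),\qquad h_0(\Lambda x,\Lambda^bt)=\Lambda^ah_0(x,t)\qquad(\Lambda>0).
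\]
Moreover $|z_0(x,t)-z_0(x',t)|\gtrsim|x-x'|$, and the curvature does not vanish for $x\ne0$.
\end{thm}

\begin{proof}
Let $m=3-\al$ and $p=a/(1+a)$, so that $\frac12<p<\frac1m$. Let $\varpi(t)$ solve $-\dot\varpi=\varpi^{(4-\al)p-1}$ with $\varpi(0)=0$ and $\varpi>0$ for $t<0$. We look for $\bar z_0=\varpi^{1-p+i\gamma}Y(y)$, where $y=\mu/\varpi$, $Y(0)=0$ and $Y'=e^{i\phi}/h$. With $J=h^{2m}\phi'$, equation \eqref{model} becomes
\[
(h^m)''=\frac{\gamma-y\phi'}h+h^m\phi'^2,\qquad J'=h^{2-\al}\Big(p-\frac{yh'}h\Big),\qquad h(0)=1,\quad h'(0)=J(0)=0 .
\]
Set $P=yh'/h$, $K=y\phi'$ and $\Theta=y^2h^{\al-4}$. With a dot for $y\,d/dy$,
\begin{equation}\label{PK}
m\dot P=\Theta(\gamma-K)+K^2+mP(1-mP),\quad\dot K=\Theta(p-P)+K(1-2mP),\quad\dot\Theta=(2-(4-\al)P)\Theta .
\end{equation}
For $\gamma>0$ the solution starts in the quadrant $P,K>0$. While it stays there, $h$ increases and $J\le pyh^{2-\al}$, that is, $K\le p\Theta$. For $I=\int_0^yh^{2-\al}$ we have $(2-\al)J=(1+(2-\al)p)I-yI'$. Thus $J\ge0$ implies
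\begin{equation}\label{hgrowth}
h\lesssim y^p\qquad(y\ge1).
\end{equation}
In particular the solution exists as long as it stays in the quadrant.

Every first exit is transversal. If $P=\dot P=0$, then $m\ddot P=\Theta((2p-1)K-p\Theta)<0$. If $K=\dot K=0$, then $P=p$ and $m\ddot K=-\Theta(\Theta\gamma+mp(1-mp))<0$. Neither is possible when coming from the inside. The corner is not reached, since $\dot K>0$ there. So the values of $\gamma$ that lead to an exit through $P=0$, and through $K=0$, form two disjoint open sets.

The first set contains all small $\gamma>0$, because for $\gamma=0$ we have $(h^m)''\sim p(p-1)y^2<0$ and $K\sim py^2$ near $0$. The second contains all large $\gamma$. Indeed, in the variable $\sqrt\gamma\,y$ the first equation tends to $(h^m)''=1/h$. Its solution has $h'>0$ and grows at least like $y^{1/m}$, so by \eqref{hgrowth} the limit of $\sqrt\gamma J$ becomes negative. By connectedness there is $\gamma>0$ with $P,K>0$ for all $y>0$. We fix it.

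By \eqref{hgrowth}, $\Theta\to\infty$ at least like a power of $y$. Let $\p$ be the derivative in the time $\int\Theta\,dy/y$. For $y\ge1$, \eqref{PK} and $K\le p\Theta$ give
\[
m\,\p P\le C-(1-p)K,\qquad\p K\le2p-P,\qquad\p(PK)\le C-c(P^2+K^2).
\]
Since $PK>0$, both $PK$ and the integrals of $P^2+K^2$ over unit intervals are bounded. The first two inequalities then show that $P$ and $K$ are bounded.

Now $V=(P-p,K-\gamma)$ is a bounded solution of
$\p V=\left(\begin{smallmatrix}0&-1/m\\-1&0\end{smallmatrix}\right)V+O(1/\Theta)$.
The matrix is hyperbolic, so $V=O(1/\Theta)$. Differentiating \eqref{PK} and repeating the argument gives the same bound for all dotted derivatives of $V$. Hence $\log h-p\log y$ and $\phi-\gamma\log y$ converge, and all $\mu$-derivatives of $z_0$ are locally bounded up to $t=0$, $\mu\ne0$. The equation then bounds the time derivatives. The scaling laws hold with $\gamma_0=-\gamma/(1-p)$, and the curvature does not vanish because $K>0$.

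Finally, \eqref{model} itself says that
\[
\frac Y{Y'}=y\,\frac{1-K/\Theta+imP/\Theta}{1-p+i\gamma}.
\]
This has modulus $\lesssim y$ and real part $\gtrsim y$. So $\p_x|z_0|\ge c$ for $x>0$, which gives the chord bound for points on the same side. For points on opposite sides use oddness and
$|z_0(x)+z_0(x')|\ge\max\{c|x-x'|,\,2|z_0(x)|-|x-x'|\}$ for $x,x'>0$.
\end{proof}

The substitution $z_0(\mu/\ep_0,\ep_0^{2-\al}t)$ multiplies the thickness by $\ep_0$. We use it once, so that for small $\tau>0$ the filament of $z_0$ is thin and embedded in $|x|\le5$. From now on $x=x(\mu,t)$ is the arclength of $z_0$, and
\[
\ell=\tau^{1/b},\qquad\rho=(x^2+\ell^2)^{1/2},\qquad\ep=\rho^{a-1},\qquad|f|_{l,\vartheta}=\sum_{i\le l}\|\rho^{i-\vartheta}\p_x^if\|_{L^\infty_{x,t}} .
\]
Thus $h_0\asymp\rho^a$ and $|\rho_t|\lesssim\rho^{1-b}$. The local time scale is $\rho^b\asymp\rho^2h_0^{\al-2}$. Put $\delta_1=(a-1)(\al-1)$, and note that $a-\al=1-b+\delta_1$.

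\begin{lemma}\label{slow}
There are $\delta\in(0,\delta_1/2)$ and $\delta_0>0$ with the following property. To each $q$ supported in $\rho\le2$ with $|q|_{3,1-b+\delta}\le\delta_0$ one can assign a solution $z=z[q]$ of
\[
\p_tz|_\mu=i\,\p_\mu\big(|z_\mu|^{\al-4}z_\m\big)+q\qquad\text{in }t<0,\ \rho\le5,
\]
with $|z-z_0|_{3,1+\delta}\lesssim|q|_{3,1-b+\delta}$. For $l\ge3$, $|z-z_0|_{l,1+\delta}$ is bounded in terms of $|q|_{l,1-b+\delta}$. Weak-$*$ convergence of such $q$ implies locally uniform convergence of $z[q]$.
\end{lemma}

\begin{proof}
Extend $z_0$ and the coefficients smoothly and homogeneously to a sector slightly larger than $t\le0$, and extend $q$ by zero. Let $(s,\vartheta)$ be smooth polar coordinates in which the dilations $(\Lambda x,\Lambda^bt)$ are the translations in $s$. Write $z=z_0+e^{(1+i\gamma_0)s}\varphi$ and $q=e^{(1-b+i\gamma_0)s}f$. The equation for the difference is $\mathcal L\varphi=f+Q(\varphi)$. Here $\mathcal L$ and $Q$ commute with translations in $s$, and $Q$ is a first $x$-derivative of an expression at least quadratic in $(\varphi,\varphi_x)$.

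The principal part of $\mathcal L$ is a multiple of $\p_t-\mathcal A\p_x^2$. The differential of $w\mapsto|w|^{\al-4}w$ is symmetric and indefinite, so $\mathcal A$ has two real nonzero eigenvalues. Hence $\mathcal L$ is quasi-elliptic: $|(i\omega+\mathcal Ak^2)^{-1}|\lesssim(|\omega|+k^2)^{-1}$. We use two standard properties of such systems.
\begin{itemize}
\item They have local parametrices, with smooth remainder kernels, which map $L^2_tH^l_x$ into $\mathcal X^l=L^2_tH_x^{l+2}\cap H^1_tH^l_x$ (see \cite{Lascar}).
\item The corresponding interior estimate with $l=0$ holds for continuous $\mathcal A$, by freezing the coefficients.
\end{itemize}

Gluing local parametrices gives a translation invariant $E$ with $\mathcal LE=I-R$, where $R$ has a smooth kernel and both kernels vanish for large $|s-s'|$. Let $\chi_*(\vartheta)$ be a cutoff equal to $1$ on a neighbourhood of $t\le0$. On functions $e^{\zeta s}\varphi(\vartheta)$ the operator $\chi_*R$ acts as a compact operator $R(\zeta)$. This is entire in $\zeta$, and tends rapidly to $0$ as $|\mathrm{Im}\,\zeta|\to\infty$ in vertical strips. By the analytic Fredholm theorem, $(I-R(\zeta))^{-1}$ has finitely many poles in $|\mathrm{Re}\,\zeta|\le1$.

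Choose $\delta\in(0,\delta_1/2)$ with no pole on $\mathrm{Re}\,\zeta=\delta$. Then $I-\chi_*R$ has an inverse equal to $I$ plus a smooth kernel of size $e^{\delta(s-s')-c|s-s'|}$. Thus $\mathcal K=E(I-\chi_*R)^{-1}\chi_*$ is a right inverse of $\mathcal L$ on $\{\chi_*=1\}$. It is bounded from $L^2_tH^3_x$ to $\mathcal X^3$, both taken uniformly on unit boxes with the weight $e^{-\delta s}$.

After cutting $Q$ off for large $\rho$, the equation $\varphi=\mathcal K(f+Q(\varphi))$ is a contraction in a small ball. The higher bounds follow by induction, applying the interior estimate to difference quotients in $x$ and using $\mathcal X^l\subset C_tH_x^{l+1}$. Finally, $\mathcal K$ and $Q$ are continuous for bounded, locally weak convergence. The last assertion then follows from local compactness and the uniqueness of the fixed point.
\end{proof}

\section{Loss of regularity}

Our main result is the following.

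\begin{thm}\label{main}
Let $1<\al<2$, and let $a,b$ be as in \eqref{exps}. There are $T>0$ and a $C^\infty$ solution $X$ of \eqref{patch} on $[-T,0)$, bounding a bounded simply connected domain at each time, with these properties as $t\to0$.
\begin{enumerate}
\item The maximal curvature is comparable to $|t|^{-1/b}$.
\item Two boundary points, whose distance along the curve is bounded below, are at a distance comparable to $|t|^{a/b}$.
\item $X(\cdot,t)$ converges uniformly. Near the origin the limit domain consists of two cusps of width $\asymp|x|^a$, whose centre line is
$C\,\mathrm{sgn}(x)|x|^{1+i\gamma_0}(1+O(|x|^\delta))$ with $C,\gamma_0\neq0$.
\end{enumerate}
\end{thm}

We first set up the problem and prove some technical lemmas. A large integer $J$, and then a small $T$, are chosen at the end. No constant depends on them. In estimates $h$ stands for $\rho^a$.

\paragraph{The curves.}
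Let $\sigma\in\mathbb T=\mathbb R/16\mathbb Z$. For $|x|\le3$ the edge $z-n$ is parametrized by $\sigma=x$, and the edge $z+n$ by $\sigma=8-x$. Given $q$, we use the pair $(z,n)$ of $z[q]$ for $|x|\le1$, that of $z_0(\cdot,0)$ for $|x|\ge2$, and interpolate with $\chi$. Two fixed smooth caps close the edges to a curve $Z(\sigma,t)$. It is embedded if $\delta_0$ and $T$ are small, by the chord bound of Theorem \ref{profile}.

Let $\mathcal Rv(\sigma)=v(8-\sigma)$. A function $v$ on $\mathbb T$ is identified on $|x|\le3$ with the pair $(v_1,v_2)=(v(x),v(8-x))$, and $v^s=(v-\mathcal Rv)/2$, $v^v=(v+\mathcal Rv)/2$. On pairs, $\p_\sigma=\mathsf S\p_x$ with $\mathsf S=\mathrm{diag}(1,-1)$. We extend $|x|$ over the caps to a smooth, positive, $\mathcal R$-invariant function $\varkappa$, and put $\rho=(\varkappa^2+\ell^2)^{1/2}$. Let $d(\sigma,\sigma')$ be the distance from $\sigma$ to $\{\sigma',8-\sigma'\}$. We take $c_0$ so small that $G^\nr$ couples only points with $d\le\rho/4$, and couples opposite edges only in $|x|\le1/2$.

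Let $\mathbf e$ be an inward unit field transversal to $Z$, parallel to $n$ for $|x|\le3$ and fixed on the caps. Define $\Phi(\sigma,\nu,t)=Z+y\mathbf e$ by
\[
y\,Z_\sigma\wedge\mathbf e+\tfrac12y^2\,\mathbf e_\sigma\wedge\mathbf e=\nu,\qquad\text{so that}\quad\Phi_\sigma\wedge\Phi_\nu=1 .
\]
We look for $X=\Phi(\sigma,v(\sigma,t),t)$, and call $\Omega_v$ the enclosed domain. Set
\[
\Psi[v;\tilde v]=\int_{\Omega_v}G^\nr(X-X')\,dX'+\int_{\Omega_{\tilde v}}G^\fr(X-X')\,dX'-\int_0^v\Phi_\nu\wedge\Phi_t\,d\nu .
\]
Since $\p_\nu(\Phi_\sigma\wedge\Phi_t)=\p_\sigma(\Phi_\nu\wedge\Phi_t)$, equation \eqref{patch} is $\mathcal D[v;v]=0$, where
\[
\mathcal D[v;\tilde v]=v_t+Z_\sigma\wedge Z_t-\p_\sigma\Psi[v;\tilde v].
\]
All our domains meet a disc of radius $R\gtrsim\rho$ about $Z(\sigma)$ in an area $\lesssim R^{1+a}$. As $a<\al$, the far potential, regarded as a function of $\sigma$ and $X$, satisfies
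\begin{equation}\label{far}
|\nabla_{\sigma,X}^l\psi^\fr|\lesssim h\rho^{1-\al-l}\qquad(l\ge1).
\end{equation}

\paragraph{The unknowns.}
Let $P_j=\chi(2^{-j}D_\sigma)$, $\Delta_j=P_j-P_{j-1}$, $\rho_j=2^{\sqrt j-j}$ and $\zeta_j=1-\chi(\rho/\rho_j)$. Telescoping $\zeta_jP_je$ splits any source $e$ as
\begin{equation}\label{split}
e=\sum_{j\ge J}e_j+g[e],\qquad e_J=\zeta_JP_Je,\quad e_j=\zeta_j\Delta_je\ (j>J),\quad g[e]=\sum_{j>J}(\zeta_j-\zeta_{j-1})P_{j-1}e .
\end{equation}
The piece $e_j$ will be removed by a term $v_j$ of $v=\sum_{j\ge J}v_j$. The slowly varying rest $g$ will be removed by changing $q$. We call $(q,g,(v_j))$ \emph{admissible} if $q,g$ are supported in $\rho\le2$, each $v_j$ is supported in $\rho\ge\rho_j$, and for all $l$
\begin{gather}
|q|_{l,1-b+\delta}\le B_l,\qquad|g|_{l,10}\le D_l,\label{A1}\\
|\p_\sigma^lv_j|\le D_l2^{j(l-11)},\qquad
|\p_\sigma^l\p_tv_j|\le\begin{cases}D_l2^{j(l-11)},&j>J,\\ D_lK\rho^{(10-l)_+}2^{J(l-10)_+},&j=J.\end{cases}\label{A2}
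\end{gather}
The $D_l$ are large constants depending only on $z_0$, the caps and the cutoffs. The $B_l$ and $K$ are fixed in and just after the next lemma. Note that $|\p_\sigma^lv|\lesssim2^{-J}\rho^{10-l}$ for $l\le10$, so $X$ is embedded.

\begin{lemma}\label{resid}
One can choose the $B_l$, and associate to every admissible triple functions $q'$ and $r$, so that $q'$ obeys the conditions imposed on $q$,
\begin{equation}\label{rflat}
|\p_\sigma^lr|\le C_{l,M}\rho^M\quad\text{for all }l,M,
\end{equation}
and $\mathcal D[0;v]=r+g$ whenever $q'=q$. The constants do not depend on $K$.
\end{lemma}

\begin{proof}
In $|x|\le1/2$ define the pair $\mathcal Iq$ by $(\mathcal Iq)^s=z_x\wedge q$ and $(\mathcal Iq)^v=-\p_x(n\wedge q)$. By \eqref{defect}, $\mathcal D[0;v]-g=\mathcal I(q-\mathcal E)$, where $\mathcal E$ is determined by
\[
z_x\wedge\mathcal E=\p_x\psi_e-z_x\wedge iF_\mu-n_x\wedge\p_tn|_\mu+g^s,\qquad n\wedge\mathcal E=\psi_o-n\wedge iF_\mu-\int_0^xg^v .
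\]
Here the far field is that of $\Omega_v$. The term $n_x\wedge\p_tn|_\mu$ is $O(\ep^2\rho^{1-b})$. So \eqref{Fid}, \eqref{far} and Lemmas \ref{long}(i) and \ref{slow} give $|\mathcal E|_{l,a-\al}\le C(B_{l+4})$.

Let $\chi_i$ be a partition of unity with $\chi_i$ supported in $\rho\asymp2^{-i}$, and let $\tilde\chi_i$ be similar functions equal to $1$ on those supports. With $\eta=\delta_1/10$, put $Sf=\sum_i\tilde\chi_i\,\chi(2^{-(1+\eta)i}D_x)(\chi_if)$. Then
\[
|Sf|_{l+5,\vartheta-5\eta}\lesssim|f|_{l,\vartheta},\qquad|f-Sf|_{l,\vartheta+\eta l'}\lesssim|f|_{l+l',\vartheta}.
\]
Define $q'=S(\chi(x/x_0)\mathcal E)$, for $T\le x_0^b$. It satisfies
\[
|q'|_{l+5,1-b+\delta}\le x_0^{\delta_1/2-\delta}\,C_l(B_{l+4}).
\]
Take $B_l=\delta_0$ for $l\le5$, and choose $x_0$ so small that the case $l=0$ gives $|q'|_{5,1-b+\delta}\le\delta_0$. The cases $l\ge1$ define $B_6,B_7,\dots$ recursively. Finally put
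\[
r=\mathcal D[0;v]-g-\chi(4x)\,\mathcal I(q-q').
\]
Near $x=0$ this equals $\mathcal I(q'-\mathcal E)$, which vanishes to infinite order in $\rho$ together with all its derivatives. Elsewhere all its derivatives are bounded.
\end{proof}

We fix $K$ so large that $|\p_\sigma^lr|+\sum_{j:\,2^{-j}\le\rho}2^{j(l-21)}\le K\rho^{20-l}$ for $l\le20$. The nonlinearity telescopes as
\begin{equation}\label{tele}
\mathcal D[v;v]=\mathcal D[0;v]+\sum_{j\ge J}(\p_t-L_j)v_j,\qquad L_j=\p_\sigma\int_0^1D_1\Psi\Big[\sum_{i<j}v_i+\theta v_j\,;\,v\Big]d\theta ,
\end{equation}
where $D_1$ is the differential in the first argument.

\paragraph{Operators at frequency $\la=2^j$.}
Let $\varrho\ge\max(\rho,\rho_j/4)$ be a smooth nondecreasing function of $\rho$, equal to $\rho$ for $\rho\ge\rho_j/2$. Then $\la\varrho\ge2^{\sqrt j-2}$, which exceeds any power of $j$ for large $j$. A \emph{symbol of size $m$}, where $|m_\sigma|\lesssim m/\varrho$, is a function $p(\sigma,k)$, independent of $k$ for $|k|\ge C\la$, with
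\[
|\p_\sigma^l\p_k^{l'}p|\lesssim m\,\la^{-l'}\varrho^{-\min(l,3)}\la^{(l-3)_+}.
\]
We write $\Op(p)=p(\sigma,D_\sigma)$. We denote by $\cO(m)$ any operator whose kernel satisfies, for all $l$ and $M$,
\[
|\p_\sigma^lK(\sigma,\sigma')|\le C_{l,M}\,m(\sigma)\la^{1+l}(1+\la d)^{-\al}\big(1+\la(d-\varrho(\sigma)/3)_+\big)^{-M}.
\]
Up to a multiplication operator, $\Op(p)$ has a rapidly decreasing kernel of width $1/\la$. Taylor's formula in $\sigma$ therefore gives
\begin{equation}\label{calc}
\begin{aligned}
\Op(p)\Op(p')&=\Op(pp'-ip_kp'_\sigma)+\cO\big(mm'(\la\varrho)^{-2}\big),\\
\Op(p)^*&=\Op(p^*-ip^*_{\sigma k})+\cO\big(m(\la\varrho)^{-2}\big).
\end{aligned}
\end{equation}
Operators involving $\mathcal R$ are treated as $2\times2$ matrices in $x$. For $\mathcal T=\cO(m)$ and an $\mathcal R$-invariant weight with $|w_\sigma|\lesssim Nw/\varrho$, Schur's test gives
\begin{equation}\label{schur}
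\|w\,\p_\sigma^l\mathcal Tf\|_{L^2}\le(C_l+C_{l,N}/j)\,\la^l\|wmf\|_{L^2}.
\end{equation}
Indeed, $w$ changes by a bounded factor over $d\le\varrho/N$, and the remaining part of the kernel contributes $C_{l,N}(\la\varrho)^{1-\al}$. It is important that $C_l$ does not depend on $N$. We say that $\mathcal T=o(m)$ if \eqref{schur} holds with $C_l=0$.

Let $\mathsf m(k)\asymp\la^{\al-1}$ be an even symbol equal to $|k|^{\al-1}$ on an annulus $|k|\asymp\la$ wide enough to contain the supports of the frequency cutoffs used below.

\begin{lemma}\label{lin}
Let the triple be admissible, let $j>J$, and let $\pi$ be a symbol of size $1$ supported in $|k|\asymp\la$.

(i) Suppose that $\pi$ is supported in $\rho\ge\rho_j$, $\la h\lesssim1$, and that all its $\sigma$-derivatives cost $1/\rho$. In the variables $(v^s,v^v/\la h_0)$,
\[
L_j\Op(\pi)=\Op(\mathcal M\pi)+o(\la^2h^{2-\al}),\qquad\mathcal M=ik\begin{pmatrix}0&\la h_0A_v\\A_s/\la h_0&0\end{pmatrix},
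\]
where $A_s,A_v$ are those of the strip of half-thickness $h_0$.

(ii) Suppose that $\pi$ is supported in $\la h\gtrsim1$. Then
\[
L_j\Op(\pi)=\p_\sigma\big(\sqrt\fc\,\mathsf m(D)\sqrt\fc+V+V^\flat-\Op(B)\mathcal R\big)\Op(\pi)+\cO(h^{1-\al}/\rho),
\]
where $B=\chi(2x)\int G(uz_x+2n)\cos(ku)\,du$. The functions $\fc\asymp1$, $V$ and $V^\flat$ are real. As symbols,
\begin{gather*}
\fc=c_\al+O(\rho^\delta),\qquad V=-B|_{k=0}+O(\rho^{1-\al}),\qquad V^\flat=O(\rho^{1-b}),\\
\fc_t=O(\rho^{-b}),\qquad V_t=O(\rho^{-b}h^{1-\al}).
\end{gather*}

(iii) For $\tau\ge1/\la$, the formula in (ii) holds without the term $B$ and with error $\cO(\rho^{-b})$.
\end{lemma}

\begin{proof}
The differential $D_1\Psi$ is the sum of \eqref{var}, with $G^\nr$ and $\dot X=\Phi_\nu\dot v$, and of the multiplication by $V^\flat=\Phi_\nu\cdot\nabla_X\psi^\fr-\Phi_\nu\wedge\Phi_t$. By \eqref{far} and Lemma \ref{slow}, $V^\flat=O(\rho^{1-b})=O(\ep h^{1-\al})$. By \eqref{A2}, on $\rho\gtrsim\rho_j$ the first ten derivatives of the curves in \eqref{tele} obey the same bounds as those of $Z$, and each further derivative costs at most $\la$. The same holds after one time derivative. So every bound below may be differentiated in $\sigma$, at fixed $u$, as the definitions require.

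(i) Here $\rho\lesssim\la^{-1/a}$. Replacing the curve by $Z$ changes the kernels by the relative amount $O(\rho^8)$. This is negligible even after the change of variables, which loses at most $\ep^{-2}$. Since $\mathbf e$ has opposite directions on the two edges, $V^\flat_1+V^\flat_2=O(\ep^2h^{1-\al})$. As $\ep\asymp\la h/(\la\rho)$, the contribution of $V^\flat$ is $\cO(\la^2h^{2-\al}/\la\rho)$.

A variation $\dot v$ corresponds to
\[
\dot z=\big(\dot v^s+O(\ep)\dot v^v\big)\mathbf b,\qquad\dot n=-\big(\dot v^v+O(\ep)\dot v^s\big)\mathbf b,\qquad\mathbf b=\big(1+O(\rho^\delta)\big)\,n/|n| ,
\]
with coefficients smooth at scale $\rho$. So the vector $U$ of Lemma \ref{long}(ii) has size $\la(|\dot v^s|+|\dot v^v|/\la h)$. The near part of $L_j\dot v$ has sinuous component $\p_x\dot\psi_e$ and varicose component $-\p_x\dot\psi_o$. By that lemma and Minkowski's inequality, we may replace the filament by the frozen strip with an error $o(\la^2h^{2-\al})$.

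For the frozen strip only the normal displacements matter, and the operator is the multiplier of Section 2 with truncated kernel. On $|k|\asymp\la$ the truncation changes $A_s$ and $A_v$ by the relative amount $O(\ep^{\al-1})$, by the bounds on the integrands in the proof of Lemma \ref{long}. Replacing $(|z_x|,h)$ by $(1,h_0)$ changes them by the relative amount $O(\rho^\delta)$. The entries of $\mathcal M$ have size $\la^2h^{2-\al}$ by Lemma \ref{flat}, so \eqref{calc} gives (i).

(ii) Take finite parts in \eqref{var} and average in $\theta$. The coefficient of $\dot v(\sigma)$ is
\[
V=\mathrm{f.p.}\oint G^\nr\big(X(\sigma)-X(\sigma')\big)\,X_\sigma(\sigma')\wedge\Phi_\nu(\sigma)\,d\sigma',
\]
and the remaining kernel is $-G^\nr(X(\sigma)-X(\sigma'))$.

On the same edge, with $u=\sigma-\sigma'$, the function $G(X(\sigma)-X(\sigma'))/G(u)$ is smooth at scale $\rho$ and symmetric. Let $\fc/c_\al$ be its value on the diagonal. By symmetry it equals $\sqrt{\fc(\sigma)\fc(\sigma')}/c_\al+O(u^2/\rho^2)$. This yields $\sqrt\fc\,|D|^{\al-1}\sqrt\fc$, with truncated kernel, and a remainder kernel $O(|u|^{2-\al}\rho^{-2})$.

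On the opposite edge, with $R=|u|+h$, we have $X(\sigma)-X(\sigma')=uz_x\mp2n+O(R^2/\rho)$. This yields $B$ and a remainder kernel $O(R^{1-\al}/\rho)$, for which each $u$-derivative costs $1/R$. Integrating the same expansions gives the assertions on $V$.

By \eqref{calc}, up to an error of relative size $(\la\rho)^{-2}$, the functions on which these kernels act have frequency $\asymp\la$. So we may integrate by parts three times in $u$, gaining $1/\la$ each time; the region $|u|\le1/\la$ is estimated directly. This also disposes of the truncations. After the outer derivative $\p_\sigma$, the two remainders are $\cO(\la^{\al-2}\rho^{-2})$ and $\cO(h^{1-\al}/\rho)$. Since $\la h\gtrsim1$, we have $\la^{\al-2}\rho^{-2}\lesssim\rho^{-b}\lesssim h^{1-\al}/\rho$.

(iii) The whole kernel of the opposite edge is $O(R^{-\al})$. After three integrations by parts its contribution is $\cO(h^{-\al}/\la h)=\cO(\rho^{-b}/\la\rho^{3a-2})$. Now $\rho\ge\la^{-1/b}$ and $3a-2<b$.
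\end{proof}

Given parameters $s$ and $N$, we measure sources of frequency $\la$ by
\[
\|f\|_j^2=\frac1T\int_{-T}^0\!\int_{\mathbb T}W^2\Big(|f|^2+\frac{|f^v|^2}{(\la\varrho^a)^2}\Big),\qquad W=\la^s\max\Big\{\frac1\varrho,\ \min\Big(\frac1\ell,\la^{1/b}\Big)\Big\}^N .
\]
The next lemma is the core of the proof. It imposes no initial or final condition.

\begin{lemma}\label{solve}
There are $c_1,C_1>0$ with the following property. Let $s,N\ge2C_1$, let $j>J$ be large in terms of $N$, and let the triple be admissible. Suppose that $\|\Delta_je\|_j\le1$ and $|\Delta_je|\lesssim\la^{-20}$. Then there are $v'_j$ and $E'_j$ with
\[
(\p_t-L_j)v'_j=\zeta_j\Delta_je+E'_j ,
\]
such that $v_j'$ obeys the conditions imposed on $v_j$,
\begin{equation}\label{supb}
|\p_\sigma^lv_j'|\le D_l\la^{l+C_1-s}\ \ (l\ge0),\qquad\mathrm{supp}\,E_j'\subset\{\rho\ge\rho_j/2\},\qquad|\p_\sigma^lE'_j|\le\la^{l-21}\ \ (l\le20),
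\end{equation}
and, for every even $l$,
\begin{equation}\label{small}
\big\|(1+\la^{c_1}1_\Sigma)\,\p_\sigma^lE_j'\big\|_j\le\Big(\frac{C_l}{\sqrt N}+\frac{C_{l,N}}j\Big)\la^l,\qquad\Sigma=\{\tau\le1/\la,\ \rho\ge\la^{-c_1-1/b}\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $f=\Delta_je$, and let $\phi(k)$ be an annular cutoff equal to $1$ on its spectrum. Let $\chi_1(|k|h_0)$ be equal to $1$ for $|k|h_0\le\xi_1$, and to $0$ for $|k|h_0\ge\xi_2$ and on the caps. Put $\pi_1=\zeta_j\phi\chi_1$ and $\pi_2=\zeta_j\phi(1-\chi_1)$. For $\tau>1/\la$ we have $\zeta_j=1$ and $\pi_1=0$, because $a<b$. Hence
\[
\zeta_jf=f_1+f_2+f_3,\qquad f_1=\Op(\pi_1)f,\quad f_2=1_{\tau\le1/\la}\Op(\pi_2)f,\quad f_3=1_{\tau>1/\la}f .
\]
We treat the three terms separately. For the last two everything takes place in $\la h\gtrsim1$, where the term with $f^v$ in the norm is irrelevant.

\medskip
\emph{1. Unstable waves.} On the support of $\pi_1$ the matrix $\mathcal M$ has size $\varsigma=\la^2h^{2-\al}$. By Lemma \ref{flat} its eigenvalues $\pm|k|\sqrt{-A_sA_v}$ are real and of the same size. Let $\mathcal G(x,t,k;r)$ be the bounded fundamental solution of
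$\p_r-ik\left(\begin{smallmatrix}0&A_v\\A_s&0\end{smallmatrix}\right)$,
with coefficients frozen at $(x,t,k)$. In the variables of Lemma \ref{lin}(i) it is $O(e^{-c\varsigma|r|})$, together with its derivatives $\rho\p_x$, $\rho^b\p_t$ and $\la\p_k$. Extend $f$ by zero in time and set
\[
v(t)=\int\Op\big(\chi(r/c\rho^b)\,\mathcal G(\cdot,t,\cdot\,;r)\,\pi_1\big)f(t-r)\,dr .
\]
In $(\p_t-L_j)v$ the jump of $\mathcal G$ produces exactly $f_1$. The rest of $\p_r\mathcal G$ cancels against $L_j$, up to $o(\varsigma)$, by Lemma \ref{lin}(i). Derivatives of the cutoffs and of the frozen coefficients cost $\rho^{-b}\asymp\varsigma(\la\rho)^{-2}$. The integral in $r$ gains $1/\varsigma$, and $\rho$ changes by a bounded factor over its range. So the error satisfies \eqref{small} with $C_l=0$. Its support does not meet $\Sigma$.

\medskip
\emph{2. Marginal and stable waves near the singular time.} We work on the interval $0<\tau<\min(T,2\la^{-\al/2})$. Choose smooth symbols $\pi,\pi',\pi''$ depending only on $|k|/\la$ and $|k|h_0$, and supported in $|k|\asymp\la$, $|k|h_0\ge\xi_0$. We require each member of the list $\pi_2,\pi,\pi',\pi''$ to equal $1$ near the support of the previous one. Put $\Pi=\Op(\pi)$, $\Pi'=\Op(\pi')$ and
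\[
\mathbb A=\pi''\big(\fc|k|^{\al-1}+V+V^\flat-B\mathcal R\big),\qquad\cP=\p_t-\p_\sigma\Op(\mathbb A),\qquad\omega=\varrho^\delta+(1+\la\varrho^a)^{1-\al}.
\]
The matrix symbol $\mathbb A$ is symmetric, and $\mathbb A_\sigma=O(\la^{\al-1}\omega/\varrho)$. Derivatives of $\pi$ in $\sigma$ or $t$ live where $\omega\asymp1$. So Lemma \ref{lin}(ii) and \eqref{calc} give
\begin{equation}\label{comm2}
(\p_t-L_j)\Pi=\Pi\cP+\cO(\la^{\al-1}\omega/\varrho).
\end{equation}
Near the support of $\pi'$ we have
\begin{equation}\label{flux}
\p_k(k\mathbb A)\gtrsim\la^{\al-1}I .
\end{equation}
For small $\rho$ this is Lemma \ref{flat}, with a relative error $O(\rho^\delta)$. For $\rho$ bounded below, the term $\fc|k|^{\al-1}$ dominates.

Let $\mathsf x$ be a smooth function on $\mathbb T$, odd under $\mathcal R$, equal to $\sigma$ for $|\sigma|\le3$. On pairs it is $x\mathsf S$. With $\rho_*=\la^{-1/b}$ define
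\begin{gather*}
\Gamma=(\varrho^{-2N}+\rho_*^{-2N})^{-1},\qquad M=\Big(\mathsf x+\frac{\la^{\al/2}\tau\varkappa^2}j\Big)\Gamma,\\
\tilde\Gamma=\Gamma\Big(1+\frac{N\Gamma}{\varrho^{2N}}\frac{\varkappa^2}{\varrho^2}+\frac{\la^{1-\al/2}\varkappa^2}j\Big).
\end{gather*}
Note that $W\le\la^s\Gamma^{-1/2}$, with equality up to a factor $2$ for $\tau\le1/\la$. We claim that, for a small fixed $c>0$,
\begin{equation}\label{Mb}
(1+\la\varrho^a)^c\,\frac{\omega|M|}\varrho\lesssim\Big(\frac{\Gamma\tilde\Gamma}N\Big)^{1/2}.
\end{equation}
We have $|M|\lesssim\varkappa\Gamma$. If $\varrho\le\rho_*$, then $(1+\la\varrho^a)^c\omega\lesssim1$, and the second term of $\tilde\Gamma$ gives \eqref{Mb}. If $\rho_*\le\varrho\le\la^{-(2-\al)/8}$, then $\omega$ is bounded by a negative power of $\la$. For larger $\varrho$ we have $\varkappa\asymp\varrho$, and $\Gamma/\tilde\Gamma$ is bounded by a negative power of $\la$. This proves the claim.

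For $\varphi\in H^1_tL^2_\sigma$ vanishing at both ends of the time interval,
\[
-2\,\mathrm{Re}\!\int\langle\cP^*\varphi,M\varphi\rangle dt=\int\langle\mathcal Q\varphi,\varphi\rangle dt,\qquad\mathcal Q=M_\tau+\p_\sigma\Op(\mathbb A)M+\big(\p_\sigma\Op(\mathbb A)M\big)^*.
\]
We compute $\mathcal Q$ by \eqref{calc}. The part $x\Gamma\mathsf S$ of $M$ gives the leading symbol $ikx\Gamma\,\mathsf S\mathbb A\mathsf S$, which is skew and cancels. At the next order it gives
\[
(x\Gamma)_x\,\mathsf S\,\p_k(k\mathbb A)\,\mathsf S,\qquad\text{with}\quad(x\Gamma)_x=\Gamma\Big(1+\frac{2N\Gamma}{\varrho^{2N}}\frac{x^2}{\varrho^2}\Big)\quad\text{on the support of }\mathbb A .
\]
The second part of $M$ contributes at least $\la^{\al/2}\varkappa^2\Gamma/j$ to $M_\tau$. This dominates everything on the caps. By \eqref{flux}, these two contributions together are $\gtrsim\la^{\al-1}\tilde\Gamma$ on the support of $\pi'$. The remaining terms are all smaller:
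\begin{itemize}
\item Terms with $\mathbb A_\sigma$ are $O(\la^{\al-1}\omega|M|/\varrho)=O(\la^{\al-1}\tilde\Gamma/\sqrt N)$, by \eqref{Mb}.
\item $\mathsf x\Gamma_\tau=O(N\la^{b-1}\Gamma)$, and $b<\al$.
\item The $\sigma$-derivative of the second part of $M$ contributes $O(\la^{\al-1}N\Gamma/j)$.
\item The leading symbol due to that part survives only through $B$. It is $O(\la^\al\rho^2e^{-c\la h}\Gamma/j)$, which is $O(\la^{\al-1}\Gamma/j)$ because $a<2$.
\end{itemize}
Hence the symbol of $\la^{1-\al}\mathcal Q$, plus $j\tilde\Gamma(1-\pi')^2$, is at least $c\tilde\Gamma$ everywhere. Subtract $c\tilde\Gamma/2$ and take the matrix square root. By \eqref{calc} and \eqref{schur} the inequality passes to operators, with errors of relative size $C_Nj^C/\la\varrho$. By \eqref{Mb} and the Cauchy--Schwarz inequality we obtain, in $L^2$ of space-time,
\[
\|\tilde\Gamma^{1/2}\varphi\|^2\lesssim\|\Xi\,\cP^*\varphi\|^2+j\|\tilde\Gamma^{1/2}(1-\Pi')^*\varphi\|^2,\qquad\Xi=\frac{\la^{1-\al}\varrho\,\Gamma^{1/2}}{\sqrt N\,\omega\,(1+\la\varrho^a)^c}.
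\]

The right side is the square of a Hilbert norm on our space of $\varphi$. Let $\varphi$ represent the functional $\int\langle f_2,\cdot\rangle dt$, and put $u=\Xi^2\cP^*\varphi$ and $u_1=j\tilde\Gamma(1-\Pi')^*\varphi$. Then
\[
\cP u=f_2-(1-\Pi')u_1,\qquad\|\Xi^{-1}u\|+\|\tilde\Gamma^{1/2}\varphi\|\lesssim\|\Gamma^{-1/2}f_2\| .
\]
Take $v=\chi(\la^{\al/2}\tau)\Pi u$. There are three kinds of errors.

The error from \eqref{comm2} satisfies \eqref{small}, by \eqref{schur} and the definition of $\Xi$. Here we use that $(1+\la\varrho^a)^c\ge\la^{c_1}$ on $\Sigma$ if $c_1$ is small.

The operators $\Pi(1-\Pi')$ and $(\Pi-1)\Op(\pi_2)$ are $\cO(\la^{-M'})$ for every $M'$. Indeed, they are products of smooth symbols with disjoint supports, in a region where $\la\rho\gtrsim\la^{1-1/a}$.

The time cutoff produces an error with a loss $\la^C$, where $C$ is independent of $N$. On its support $W\le\la^{-N(1-\al/2)/b}\la^s\Gamma^{-1/2}$, which compensates for the loss.

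\medskip
\emph{3. Stable waves at earlier times.} For $\tau\ge1/\la$ we have $|V|\ll\la^{\al-1}$. So the symmetric operator $\mathbb B=\sqrt\fc\,\mathsf m(D)\sqrt\fc+V$ is comparable to $\la^{\al-1}$. Let $P=P_{j+C}$ with $C$ large, and solve backward in time
\[
\cP u:=u_t-\p_\sigma P(\mathbb B+V^\flat)u=f_3,\qquad u=0\ \text{ for }\tau\le1/\la .
\]
The operator $\p_\sigma P$ is skew. By Lemma \ref{lin} and \eqref{calc}, both $\mathbb B_t$ and the symmetric part of $\mathbb B\,\p_\sigma PV^\flat$ have norm $\lesssim\la^{\al-1}/\tau$. Differentiating $\langle\mathbb Bu,u\rangle$ gives
\[
\|u(\tau)\|_{L^2}\lesssim\int_{1/\la}^\tau(\tau/\tau')^C\|f_3(\tau')\|_{L^2}\,d\tau' .
\]
Here $W=\la^s\tau^{-N/b}$, so Hardy's inequality yields $\|u/\tau\|_j\lesssim N^{-1}\|f_3\|_j$.

Let $H=k(\fc|k|^{\al-1}+V)$. Let $\pi$ be a smooth function of $|H|/\la^\al$, equal to $1$ on the spectrum of $f$ and supported in $|k|\asymp\la$. Put $\Pi=P\,\Op(\pi)$, so that $\Pi f_3=f_3$. The Poisson bracket of $H$ and $\pi$ vanishes, and therefore
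\[
[\p_\sigma P\mathbb B,\Pi]=\cO(\la^{\al-2}\rho^{-2})=\cO(\rho^{-b}).
\]
Also $\Pi_t$ and $[\p_\sigma PV^\flat,\Pi]$ are $\cO(\rho^{-b})$. By Lemma \ref{lin}(iii), $(\p_t-L_j)\Pi=\Pi\cP+\cO(1/\tau)$. So the error of $v=\Pi u$ satisfies \eqref{small}.

\medskip
\emph{Pointwise bounds.} We have $W\ge\la^{s-1}$. In the norms averaged in time, the functions $u$ and $u_t$ of steps 2 and 3 are therefore $O(\la^{C-s})$ in $L^2$. So are $\tilde\Gamma^{1/2}\varphi$ and its time derivative, since $\cP^*\varphi=\Xi^{-2}u$. Hence $u$ and $u_1$ are $O(\la^{C-s})$ in $L^\infty_tL^2_\sigma$, with $C$ independent of $s$, $N$ and $T$. The integrals in step 1 obey the same bound.

In each step $v$ is the output of a cutoff operator that does not depend on the triple, which explains the constants $D_l$. Apart from terms of the above size, $v_t$ contains only cutoffs of $f$. Likewise the error contains only $(\Pi-1)f_2$. Since $|f|\lesssim\la^{-20}$, the bounds \eqref{A2} and \eqref{supb} follow for $C_1$ large. The supports are as stated because $L_j$ has range $\rho/4$.
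\end{proof}

To reach $C^\infty$ regularity we let the parameters depend on $j$. Choose nondecreasing sequences $s_j\le N_j\le\log j$, tending to infinity, with increments at most $1/j$.
\begin{itemize}
\item $N_j$ grows so slowly that, for large $j$, Lemma \ref{solve} applies, and all constants depending only on $N\le N_j$ and $l\le20N_j$ are at most $j^{1/4}$.
\item $s_j$ grows so slowly that $C_l\le N_j^{1/8}$ for $l\le2s_j$ and large $j$.
\end{itemize}
From now on $\|\cdot\|_j$ is defined with $s_j$ and $N_j$.

\begin{cor}\label{levels}
If $J$ is large, the error in Lemma \ref{solve} satisfies
\begin{equation}\label{tenth}
\|\Delta_iE'_j\|_i\le\tfrac1{10}\,2^{-|i-j|}\qquad\text{for all }i>J .
\end{equation}
\end{cor}

\begin{proof}
For even $l$, \eqref{schur} gives $\|\Delta_iE\|_i\le(C_l+C_{l,N_i}/i)2^{-il}\|\p_\sigma^lE\|_i$. We compare the weights of $\|\cdot\|_i$ and $\|\cdot\|_j$ on the support of $E_j'$, where $\rho\ge2^{-j}$, using the bound on the increments.

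For $i\le j$ their ratio is $\lesssim2^{(C-s_J)(j-i)}$, and \eqref{small} with $l=0$ suffices.

For $i>j$ it is $\lesssim2^{(s_i+C)(i-j)}$, with an extra factor at most $2^{N_i(i-j)}$ on the set $\{\tau<2^{-j},\,\rho>2^{-i/b}\}$. If $i-j\le\sqrt j$, this set lies in $\Sigma$ and the extra factor is at most $2^{c_1j}$. Taking $l$ between $s_i+C+1$ and $2s_i$ then gives a bound $o(1)2^{-(i-j)}$ as $J\to\infty$. If $i-j>\sqrt j$, take $l$ close to $4N_i$. This leaves a spare factor $2^{-(i-j)}\le1/i$, which absorbs the constants.
\end{proof}

\begin{proofthm}
Let $\mathcal C$ be the set of $(q,g,(v_j),(E_j))_{j\ge J}$ such that
\begin{itemize}
\item $(q,g,(v_j))$ is admissible, and the $v_j$ with $j>J$ obey the first bound in \eqref{supb};
\item all $E_j$ obey the last two conditions in \eqref{supb}, and \eqref{tenth}.
\end{itemize}
This set contains $0$. It is convex, and it is compact and metrizable in the product of the weak-$*$ topologies. Given an element of $\mathcal C$, take $q'$ and $r$ from Lemma \ref{resid}, and put
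\[
e=-r-\sum_{j\ge J}E_j,\qquad g'=g[e].
\]
Associate to it the set of all $(q',g',(v'_j),(E'_j))\in\mathcal C$, with these $q'$ and $g'$, that satisfy
\begin{equation}\label{rel}
(\p_t-L_j)v'_j=e_j+E'_j\qquad(j\ge J).
\end{equation}
This set is convex. We check that it is not empty if $J$ is large and then $T$ is small.

By the choice of $K$ we have $|\p_\sigma^le|\le K\rho^{20-l}$ for $l\le20$. The $j$-th term of $g[e]$ lives on $\rho\asymp\rho_j$. There its derivatives $(\rho\p_x)^l$ are $\lesssim K2^{l\sqrt j}\rho_j^{20}\lesssim K2^{-J}\rho^{10}$. So $g'$ satisfies \eqref{A1}.

For $j>J$, \eqref{rflat} and the slow growth of $N_j$ give $\|\Delta_jr\|_j\le1/2$. Together with \eqref{tenth} this gives $\|\Delta_je\|_j\le1$. Lemma \ref{solve} and Corollary \ref{levels} then provide $v'_j$ and $E'_j$.

For $j=J$ take $v'_J=\int_0^te_J$ and $E'_J=-L_Jv'_J$. The required bound on $\p_tv_J'=e_J$ follows from that on $e$. The supports are correct because $\rho$ increases with $\tau$. By \eqref{var},
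\[
|\p_\sigma^lv_J'|\le TKD_l2^{Jl},\qquad|\p_\sigma^lE_J'|\le TC_l2^{J(l+3)} .
\]
Taking $l$ close to $10N_i$ gives \eqref{tenth} for $i\ge2J$. The remaining conditions hold once $T$ is small in terms of $J$.

The graph of this correspondence is closed. Along a convergent sequence, the $v_j$ and $v_j'$ converge uniformly with all their $\sigma$-derivatives, by \eqref{A2}. So does $Z$, locally in $\rho>0$, by Lemma \ref{slow}. The far fields converge by dominated convergence. The quantities $q$, $g$, $E_j$, $E_j'$ and the time derivatives converge only weakly, but they enter $\mathcal E$, $r$ and \eqref{rel} linearly, with strongly convergent coefficients.

We now use the Kakutani--Fan--Glicksberg theorem \cite{Glick}: a correspondence with closed graph and nonempty convex values, from a nonempty compact convex subset of a locally convex Hausdorff space to itself, has a fixed point. At a fixed point, \eqref{tele}, Lemma \ref{resid}, \eqref{rel} and \eqref{split} give
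\[
\mathcal D[v;v]=r+g+\sum_j(e_j+E_j)=r+e+\sum_jE_j=0 .
\]
Thus $X=\Phi(\sigma,v,t)$ is an embedded closed curve solving \eqref{patch} for $-T\le t<0$. Since $s_j\to\infty$, \eqref{supb} shows that $v$ is $C^\infty$ in $\sigma$, uniformly in time. So $X$ is smooth in $\sigma$ and locally Lipschitz in $t$ for $t<0$. Written locally as a normal graph over a fixed curve, it is smooth in time by \eqref{patch}. After a reparametrization it is therefore a $C^\infty$ solution.

It remains to describe the singularity. The points $X(0,t)$ and $X(8,t)$ are separated along the curve by the caps. Their distance is $2|n(0,t)|+O(\ell^{10})\asymp\tau^{a/b}$, which is assertion 2.

Near the neck, $X_x=z_{0,x}+O(\rho^\delta)$ and $X_{xx}=z_{0,xx}+O(\rho^{\delta-1})$. The curvature of $z_0$ is $O(1/\rho)$, and at $x=\ell$ its modulus is a positive multiple of $1/\ell$. Away from the neck the curvature is bounded. This proves assertion 1.

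Finally, $|X_t|\lesssim\rho^{1-b}\le\tau^{1/b-1}$ is integrable in time. Assertion 3 now follows from Lemma \ref{slow} and the scaling laws of Theorem \ref{profile} at $t=0$.
\end{proofthm}

\begin{rem}
By uniqueness \cite{GP}, this is the solution of the Cauchy problem with the smooth datum $\Omega(-T)$. Its lifespan in $H^k$ is exactly $T$ for every $k\ge3$. For each $\al$ the rates of blow-up $1/b$ fill an interval, all of it above the value $1/\al$ suggested by scaling.
\end{rem}

\begin{rem}\label{limits}
The datum is selected by the fixed point. We do not claim that the singularity is stable, or that it is reached from an ellipse. The hypothesis $\al>1$ makes $g_0$ finite and the limit equation \eqref{model} local. At $\al=1$ the nonlocal terms are smaller only by a logarithm, which the positive weight $\delta$ of Lemma \ref{slow} cannot absorb.
\end{rem}

\end{document}
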